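# Unknotting number one and splitting number one are decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether an arbitrary link in S³ has unlinking number one, splitting number one or total splitting number one. In particular, it is decidable whether a knot has unknotting number one. We also prove the conjecture of Coward and Lackenby that a non-trivial knot has only finitely many unknotting crossing changes.

## 1. Introduction

For a link L ⊂ S³, let u(L), s(L) and ts(L) be the least numbers of crossing changes that turn L into an unlink, a split link and a totally split link. Define s_d(L) and ts_d(L) likewise, allowing only crossing changes between distinct components.

**Previous results.** Lackenby [La2] gave an algorithm deciding whether each of these five numbers equals 1, and listing the splitting crossing changes, under four hypotheses:

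- L is hyperbolic;
- L is 2-string prime;
- L has at least two components;
- if L has exactly two components, their linking number is zero.

To my knowledge this is the strongest general result. For knots, unknotting number one was known to be decidable for special classes, such as alternating knots [Mc] and large algebraic knots [GL2]. Algebraic unknotting number one was recently shown to be decidable [BP]. Coward and Lackenby [CL, Conjecture 1.3] conjectured that a knot has finitely many unknotting crossing changes, and proved this in genus one. The analogous finiteness for generalised crossing changes of order at least two is in [La1].

**New results.** We remove all four hypotheses.

**Theorem 1.** *There is an algorithm which, given any link L in S³, decides whether u(L) = 1. If L has at least two components, it also decides whether s(L) = 1, s_d(L) = 1, ts(L) = 1 and ts_d(L) = 1.*

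Call a crossing change *reducing* if it produces a split link or the unknot.

**Theorem 2.** *Let L be a non-trivial knot or a prime non-split link. Up to isotopy of (S³, L), it has finitely many reducing crossing changes, and there is an algorithm that lists them, possibly with repetitions.*

A crossing change determines two crossing circles [La2, Lemma 3.1], so Theorem 2 implies the Coward–Lackenby conjecture. We claim no bound on the running time, and no analogue of the exponential counting bound of [La2].

**Method.** A crossing change along an arc α gives a 2-complex in which the meridians at the two ends of α commute. If the change is reducing, this complex contains a homologically non-trivial sphere. Section 4 deduces that the geodesic homotopic to α is short or periodic. Section 5 bounds the periodic arcs, using reduction modulo primes and an S-unit equation.

The sign count in Section 4 is inspired by ordering arguments for one-relator groups [DH, LW], and the reduction of diagrams by group-theoretic Dehn filling [Os]. Lemma 6 extends the absence of "(n,n,n)-triples" of horoballs [GMM].

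We freely use the standard algorithms for recognising unknots, split links, S³ and fibres, and for prime and JSJ decompositions [Ma]. A hyperbolic structure can be computed with algebraic holonomy and a fundamental polyhedron [La2, §8]. So we can bound the systole from below, list the horoballs meeting a compact set, and list the elements that move a point of a compact set a bounded distance.

## 2. Crossing changes

A crossing change replaces a trivial 2-string tangle L ∩ B in a ball B by a trivial tangle at distance two. Call the new link L∘. The one or two components meeting B are *involved*.

Let X, X∘ and N be the exteriors of L, L∘ and L ∪ B. Then X and X∘ are obtained from N by attaching 2-handles along curves a and b in ∂B respectively, with |a ∩ b| = 4.

Let α ⊂ X be the core arc of the tangle L ∩ B. Let Θ be the union of α with a meridian at each end, and let x, y ∈ π₁Θ be these meridians. The tangle exterior deformation retracts to Θ, and b becomes the commutator [x,y]. Put

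W = X ∪ (a 2-cell attached along [x,y]).

Symmetrically, W is homotopy equivalent to X∘ with a 2-cell attached along a commutator [x′,y′] of meridians of involved components.

Until Section 7, L is non-split and is not the unknot.

**Lemma 3.** *If the crossing change is reducing, the Hurewicz map π₂(W) → H₂(W) is non-zero.*

*Proof.* A splitting sphere is non-zero in H₂(X∘), and H₂(X∘) injects into H₂(W). If L∘ is the unknot, then W ≃ S¹ ∨ S². ∎

Orient L. Let χ(L) be the largest Euler characteristic of a Seifert surface without closed components, and call a surface attaining it *taut*. Let L₀ be the oriented smoothing of the crossing. We use two known results.

1. Two of χ(L), χ(L∘), χ(L₀) − 1 are equal and no larger than the third [ST2, Theorem 1.4].
2. If a coherent band surgery increases χ, the band lies in a taut Seifert surface of the original link ([ST2], [HS]; see [BIRS, §4]).

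The next lemma is essentially [ST2, Proposition 3.1].

**Lemma 4.** *If the crossing change is reducing, L has a taut Seifert surface F containing a plumbed Hopf band with spanning arc α. The crossing change is a full twist of F along α.*

*Proof.* Suppose χ(L∘) ≤ χ(L). By (1), χ(L∘) < χ(L₀). By (2), L∘ has a taut Seifert surface containing the crossing as a band. If L∘ is split, some splitting sphere misses this incompressible surface, and so splits L. If L∘ is the unknot, the surface is a disc, and twisting the band gives a disc bounded by L. Both are excluded.

So χ(L) < χ(L∘). By (1) and parity, χ(L₀) = χ(L) + 1 < χ(L∘). By (2), L₀ has a taut Seifert surface containing the band that turns it into L∘. Plumb a Hopf band of the appropriate sign along the spanning arc of this band. This gives the required surface for L, with Euler characteristic χ(L₀) − 1 = χ(L). ∎

The plumbing provides a *product disc* Δ in X cut along F [CL, §2]. Its boundary consists of a copy of α, two arcs crossing the annuli ∂X − ∂F at the ends of α, and another arc in F.

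### Hyperbolic conventions

From now until the end of Section 6, L is hyperbolic and G = π₁X ⊂ PSL₂(ℂ). We fix which components are involved, since there are finitely many choices.

Take a G-invariant family of disjoint closed horoballs H_p, one at each parabolic point p. An essential arc α determines a pair (p,q) of distinct parabolic points, up to the action of G. Let α̃(s) be the unit-speed geodesic from p to q that leaves H_p at s = 0. Let s = ℓ be where it enters H_q. Call α *tame* if α̃ meets no horoball of an involved cusp other than H_p and H_q.

**Lemma 5.** *One can compute a family of horoballs for which the arc of every reducing crossing change is essential and tame.*

*Proof.* Take F from Lemma 4, and let F₁ be its component containing α. It is π₁-injective. Since F has one boundary curve on each torus, the lines over ∂F in a boundary plane of the universal cover lie at distinct heights for the class dual to F. So a lift of F₁ meets each boundary plane in at most one line.

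Hence essential arcs of F₁, including α, are essential in X, and χ(F₁) < 0. Seifert's algorithm gives a bound on |χ(F₁)|.

*Claim.* Suppose γ ≠ 1 preserves a lift F′ of F₁ and an involved boundary plane Π. Then F′ meets Π, so γ is peripheral in F₁.

The element γ has intersection number zero with F, so it preserves each line over ∂F in Π. Suppose F′ misses Π. In the tree dual to F, γ fixes the shortest path from the line determined by Π to the edge F′. So γ preserves a complementary region Y that meets Π in a strip, and a lift F″ of a component of F that bounds Y and misses Π.

Some lift of Δ to Y crosses the strip. It does so exactly once, since α is essential. Its other arcs lie on a different boundary plane or on lifts meeting Π, so it misses F″. This compact disc separates Y, with the two ends of the strip on different sides. But a γ-invariant line in F″ stays a bounded distance from the strip, so it must meet the disc. This contradiction proves the claim.

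Extend α to an ideal triangulation of F₁ and straighten. This gives a complete hyperbolic metric on F₁ of area 2π|χ(F₁)|, and an equivariant 1-Lipschitz map ℍ² → ℍ³ sending a lift of α onto α̃.

Start with any horoball family. Suppose a point z of this lift maps to depth greater than h in an involved horoball H. The area bound gives γ ≠ 1 in π₁F₁ moving z at most a computable distance h₁. If h > h₁, then γ preserves H. By the claim, γ fixes a cusp ζ ∈ ∂ℍ² that maps to the centre of H.

Let U be the horodisc at ζ whose quotient has area 1. If z ∉ U, then z lies within a computable distance of a point where the maximal horodisc at ζ touches a translate. So a parabolic with a different fixed point moves z at most a computable distance h₂. For h > h₂ this parabolic would also preserve H, which is impossible.

Thus z ∈ U. A lift of a simple geodesic that meets U ends at ζ, so H is H_p or H_q. It therefore suffices to shrink all the horoballs by more than max(h₁,h₂). ∎

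We fix this family of horoballs.

## 3. Polygons made from translates of one geodesic

Let β be a unit-speed geodesic in ℍ³ and let d ∈ {3,4}. For i ∈ ℤ/d, take signs σ_i = ±1 and elements g_i ∈ G with g_i ≠ g_{i+1}. These data form an *ideal polygon* if

g_iβ(σ_i∞) = g_{i+1}β(−σ_{i+1}∞) for all i.

They form a *(Λ,R)-polygon* if

dist(g_iβ(σ_i t), g_{i+1}β(−σ_{i+1}t)) ≤ Λ for all i and all t ∈ [0,R].

**Lemma 6.** *In an ideal polygon, Σσ_i = 0. If the signs alternate, β is the axis of a loxodromic element of G.*

*Proof.* The group G is discrete and torsion-free. So non-trivial elements with a common fixed point at infinity have the same fixed points, and no element swaps two points at infinity. In particular, the two ends of an axis lie in different orbits.

If β is an axis, all the g_iβ coincide as oriented lines, so the signs alternate. Suppose β is not an axis. We show that d = 4 and that opposite sides have opposite signs.

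Let the i-th side run from the vertex ξ_i to ξ_{i+1}. If σ_i ≠ σ_{i+1}, then ξ_{i+1} has non-trivial stabiliser. If σ_i = σ_{i+1}, all vertices lie in one orbit. So if some vertex has trivial stabiliser, all do and all signs agree. The elements g_i⁻¹g_{i+1} then all equal one element w, and w^d = 1. This is impossible.

So all vertex stabilisers are non-trivial, and they are abelian. Equivariantly assign to each point ξ in the orbits of the vertices a vector v_ξ ∈ 𝔰𝔩₂(ℂ), the traceless part of a matrix representing a non-trivial element fixing ξ. Write v_i for v_{ξ_i}. The group G acts faithfully on this 3-dimensional space, preserving the trace form and the determinant.

No two distinct vertices are the ends of an axis, since they span a side or lie in one orbit. So their vectors have no common eigenline, and hence span a non-degenerate plane. Also, ⟨v_i,v_{i+1}⟩ is independent of i. Note that a vector is determined by its inner products and its determinant with a basis of a non-degenerate plane.

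*Suppose d = 3.* Two consecutive signs agree, so after renumbering some w ∈ G takes (v₁,v₂) to (v₂,v₃). The vectors wv₃ and v₁ have the same inner products and determinant with v₂, v₃. So wv₃ = v₁, and w has order three. This is a contradiction.

*Suppose d = 4 and σ₁ = σ₃.* Some w ∈ G takes (v₁,v₂) to (v₃,v₄). We have ξ₁ ≠ ξ₃ and ξ₂ ≠ ξ₄, since no non-trivial element preserves β.

The distinct vectors v₂, v₄ have the same norm and the same inner products with v₁, v₃. So they are mirror images in the span of v₁, v₃, and

det(v₃,v₄,v₁) = det(v₁,v₂,v₃) = det(v₃,v₄,wv₃).

The vectors wv₃ and v₁ also have the same inner products with v₃, v₄. So wv₃ = v₁, and w has order two. This is again a contradiction. The case σ₂ = σ₄ is the same. ∎

**Lemma 7.** *Given Λ, one can compute R = R(Λ) with the following property. Every (Λ,R)-polygon has Σσ_i = 0. If moreover its signs alternate and β(0) lies on the boundary of one of our horoballs, then no g_i⁻¹g_{i+1} is parabolic.*

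*Proof.* Assume g₁ = 1. Every g_i then moves z = β(0) at most 2Λ.

First suppose z is not at depth greater than 2Λ in a horoball. After conjugating, z lies in a fixed compact semialgebraic set, and the g_i lie in a computable finite set. Fix g_i and σ_i that violate the conclusion. The geodesics β giving a (Λ,R)-polygon form a compact set, which decreases as R grows.

A geodesic in all these sets would give an ideal polygon, contradicting Lemma 6. (In the alternating case, g_i⁻¹g_{i+1} would fix an end of an axis, so could not be parabolic.) Hence one of the sets is empty. We may take Λ and R to be logarithms of integers. Emptiness is then decidable by Tarski's theorem, so we find R by search.

Now suppose z is at depth greater than 2Λ in a horoball. Put its centre at ∞ and z at height 1. The g_i are then translations of ℂ of length at most 2 sinh Λ. Allow all such translations, whether or not they lie in G. This is again a compact semialgebraic family.

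An ideal polygon in this family with Σσ_i ≠ 0 has two equal consecutive signs. So a translation takes one end of β to the other, and both ends are finite. Since the polygon closes up, (Σσ_i)(β(∞) − β(−∞)) = 0, which is absurd. Compactness and search give R as before. ∎

## 4. Long arcs are periodic

**Theorem 8.** *One can compute Λ₀ with the following property. Let α be a tame arc with ℓ > Λ₀ for which π₂(W) → H₂(W) is non-zero. Then some g ∈ G − {1} moves every point of α̃[0,ℓ] at most Λ₀.*

The proof builds a hyperbolic surface whose area is small compared with its number of sides, and then bounds that area from below.

### Step 1. A reduced planar diagram

A *diagram* is a map f: (Q,∂Q) → (X,Θ), where Q is a compact connected planar surface. We homotope each boundary curve to be constant or immersed in Θ. The arcs of ∂Q that cover α are the *sides*. Let n be the number of boundary curves and E the number of sides.

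A boundary curve is *balanced* if it is null-homologous in Θ. The union of Θ and the 2-cell is homotopy equivalent to a torus. So a balanced curve bounds a disc there, unique up to homotopy. If all boundary curves are balanced, capping them off gives a class [Q] ∈ H₂(W).

Call a diagram *non-trivial* if it has exactly one unbalanced boundary curve, or if it has none and [Q] ≠ 0. One exists: make a homologically non-trivial sphere transverse to the centre of the 2-cell. Choose a non-trivial diagram minimising n + E.

Since X is aspherical, n ≥ 1. No boundary curve is null-homotopic in Θ, as we could cap it off. So every balanced curve has at least four sides. If n = 1, the boundary curve has a side, because x and y have infinite order. Hence

E > 0 and E ≥ 4(n − 1).

We claim:

**(R)** No simple arc in Q with its ends on sides is mapped to a path homotopic rel endpoints into α, unless the arc is parallel to a subarc of a side.

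Suppose κ is such an arc. Slide its ends so that they have the same image, or are very close together if they lie on one side. Homotope f so that f(κ) ⊂ α, and cut along κ. After tightening, there are at most E sides in total.

If κ joins different boundary curves, the result is a non-trivial diagram with smaller n. This contradicts minimality.

Otherwise a boundary curve w is cut into w₁ and w₂, and we obtain diagrams Q₁, Q₂ with n + 1 boundary curves in total. One of them is non-trivial. To see this, number them so that all boundary curves of Q₁ other than w₁ are balanced. If w₁ is unbalanced, Q₁ is non-trivial. If w₁ is balanced, w₂ is homologous to w. Then either Q₂ has exactly one unbalanced curve, or [Q₁] + [Q₂] = [Q] ≠ 0.

By minimality, the other piece is a disc whose tightened boundary has no sides. This boundary is a power of x or y that is trivial in G, so it is trivial in π₁Θ. As w is immersed, κ must be parallel to a subarc of a side. This proves (R).

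### Step 2. Removing peripheral arcs

Consider more generally maps f: Q → X of compact connected orientable surfaces such that:

- ∂Q contains E > 0 disjoint sides, each mapped homeomorphically onto α;
- the rest of ∂Q is mapped into ∂X;
- (R) holds.

The arcs between consecutive sides are *spikes*. Orient the sides by α. A spike is *mixed* if it joins an initial end to a terminal end, and *pure* otherwise. Let m be the number of mixed spikes, and put T = E − 2χ(Q).

We always have T ≥ 1. Indeed, a disc with one side would make α inessential. The two sides of a disc with two sides would lift to the same lift of α, contradicting (R).

The diagram from Step 1 has m = 0 and T = E + 2n − 4. So it satisfies

T + m < 3E/2. (∗)

Among the maps satisfying (∗), choose one with T minimal. Then:

**(N)** No simple arc with its ends in ∂Q − (sides) is mapped to a path homotopic rel endpoints into ∂X, unless the arc is parallel into ∂Q − (sides).

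Indeed, homotope such an arc into ∂X and cut along it. This preserves E and (R), lowers T by 2, and raises m by at most 2. No resulting component is a disc without sides, so each has T ≥ 0. Some component therefore satisfies (∗) with smaller T, a contradiction.

Delete ∂Q − (sides) and take an ideal triangulation. It has T triangles, and by (N) all its edges are essential in X. Straighten them. Then Q becomes a complete hyperbolic surface of area πT, whose boundary consists of E geodesic lines. Its universal cover Q̃ is a convex subset of ℍ², with an equivariant 1-Lipschitz map to ℍ³.

Each boundary line e of Q̃ maps isometrically onto g_e α̃ for a unique g_e ∈ G. The parameter s of α̃ thus gives each point of ∂Q a *position*.

### Step 3. Strips

Compute ε ∈ (0,1/2) with these two properties.

**(E1)** No non-trivial element of G moves a point on the boundary of one of our horoballs a distance at most ε.

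**(E2)** There are no g ∈ G, geodesic β and numbers s, s′ with |s − s′| ≤ 1 such that dist(β(s+t), gβ(s′−t)) ≤ ε for all t ∈ [0,1].

An element violating (E2) is O(ε)-close to a half-turn, so its trace is O(ε). The systole bound excludes this for small ε.

Let e, e′ be distinct boundary lines of Q̃, and let z ↦ z′ be the reflection of ℍ² exchanging them. Their *strip* is the union of the segments [z,z′] with z ∈ e and dist(z,z′) ≤ ε, if there are any. Its *length* is the length of its intersection with e.

Distinct strips are disjoint, since no disc of radius less than 1/2 meets three disjoint half-planes. They descend to embedded strips in Q. By (R), g_e ≠ g_{e′} for every strip.

A strip is *parallel* if the positions of z and z′ increase together, and *antiparallel* otherwise. Seen from e, its *shift* is

δ = position(z′) − position(z).

The shift is constant on a parallel strip. By (E2), |δ| > 1 throughout an antiparallel strip of length at least 2, so δ has constant sign there.

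The strips of infinite length correspond to the spikes, and we call them spikes too. Horospheres pull back to horocycles in a spike, which gives the following.

- A pure spike is parallel with δ = 0, and g_e⁻¹g_{e′} is parabolic. By (E1), its positions lie in s < 0 or in s > ℓ.
- A mixed spike is antiparallel, and the positions of z and z′ sum to ℓ. On the initial end it has δ > 0 and s < ℓ/2. On the terminal end it has δ < 0 and s > ℓ/2.

Remove from Q any collection of strips that includes all spikes. Call the remaining components *regions*, and the remaining arcs of ∂Q *corners*. A region P with d corners has *index* d − 2χ(P). Removing a finite strip adds two corners and raises χ by one, so

the indices of the regions sum to T.

A disc region has d ≥ 3, as one sees in Q̃. So every region has index at least d/3. Applying this to the collection of all strips, and using (∗), shows that there are fewer than 2E finite strips.

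The perpendiculars of length ε/4 at boundary points in no strip are disjoint. So these points have total length at most 4πT/ε < 19E/ε.

### Step 4. Choosing a scale

Let D₀ = 1/ε, and define

D_{j+1} = max(10⁶D_j, R(10⁶D_j)), Λ₀ = D₄₀₀₀.

Consider the lengths of the finite strips and the values |δ| of the finite parallel strips. There are fewer than 4E such numbers. So for some j < 4000, at most E/1000 of them lie in (D_j, D_{j+1}]. Call the corresponding strips *awkward*, and put D = 10⁴D_j.

A *band* is a strip of length greater than D_{j+1}; spikes are bands. From now on, regions and corners are those obtained by removing the bands.

A corner is *bad* if it is longer than D, or if it meets or abuts an awkward strip. At most 4E/1000 corners meet or abut awkward strips. The remaining corners have total length at most 19E/ε + 4E·D_j ≤ 23E·D_j, so fewer than 3E/1000 of them are longer than D.

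A side is *good* if none of its corners is bad, and none lies in a region that has at most four corners and has a bad corner. At most 28E/1000 sides fail to be good. So at least 15E/16 sides are good.

### Step 5. Signs along a good side

A *tie* is a parallel band with |δ| ≤ 2D. Give ties the sign 0. Give every other band, seen from one of its two sides, the sign of δ. That sign is reversed when seen from the other side.

*All positions on a finite band lie in [−1, ℓ+1].* Suppose a point z of the band has position outside this interval. It maps to depth greater than 1 in an involved horoball, so z′ maps into the same horoball. By tameness, z′ lies on an end of its side that converges to the centre of this horoball.

Slide the endpoints of [z,z′] out along these two ends. The arc stays simple in Q. This is clear if z and z′ lie on different sides of Q. If they lie on the same side, the band is antiparallel, because Q is orientable. Their depths differ by at most ε while |δ| > 1, so they lie on opposite ends, and again the arc stays simple. It is not parallel into a spike, since the band is finite. This contradicts (N).

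*If a good side begins with a pure spike, the next band is finite and has sign 0 or +.* That band begins at a position at most D. Since ℓ/2 > D, it is not the terminal spike. If it is parallel, then δ ≥ −1 − D, so it is a tie or has sign +. If it is antiparallel, the position of z′ falls by more than D_{j+1} along it and stays at least −1. So that position starts above D, and the sign is +.

Symmetrically, the band before a pure terminal spike is finite and has sign 0 or −.

List the signs of the bands along a good side. At each end that has a mixed spike, add a fictitious 0 and a fictitious corner. The list then begins and ends with 0. Its second term is 0 or +, and its penultimate term is 0 or −.

If some list has exactly three terms, it is 0, 0, 0. Then a single tie covers the positions [D, ℓ−D]. So g = g_e⁻¹g_{e′} ≠ 1 moves each point of α̃[0,ℓ] at most 4D + 1 ≤ Λ₀, and the theorem holds.

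We now assume that every list has at least four terms, and derive a contradiction.

### Step 6. Weights

Call a corner *null* if its two adjacent bands both have sign + or both have sign −. Call it *special* if they have opposite non-zero signs, or if one is a pure spike and the other is a tie.

On good sides, give null corners weight 0 and special corners weight 3/5. Give all their other corners, including fictitious ones, weight 1/2. Corners on the remaining sides have weight 0.

**Every good side has weight at least 8/5.** Its first and last corners each have weight at least 1/2. If the second term of its list is 0, then the first corner is special, and the second corner has weight at least 1/2. This gives 8/5. The case where the penultimate term is 0 is symmetric. Otherwise the list passes from + to −. It does so either at a special corner or through a tie, which gives two further corners of weight at least 1/2.

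**Every region has weight at most its index.** A region with d corners has weight at most 3d/5. This suffices if it is not a disc, or if d ≥ 5. So consider a disc region with d ∈ {3,4} and positive weight. It has no bad corner.

Direct each band that is not a tie transversely, from lower position to higher. Going round the region, each such band points forwards or backwards. A corner is null exactly when one of its bands points forwards and the other backwards.

*Case 1: both directions occur.*

Suppose d = 3. The corner between a forward and a backward band is null. If the third band is a tie, the other two corners are not special. If it is not a tie, one of them is null. In either case the weight is at most 1.

Suppose d = 4. If there is a null corner, the weight is at most 9/5. Otherwise the bands are, in order, forward, tie, backward, tie. Then no corner is special, and the weight is at most 2.

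*Case 2: all bands that are not ties point the same way.*

Go round the region in that direction. The position falls by at most D along a corner and by at most 2D across a tie. It rises across every other band. So the positions of all the corners lie in an interval of length 12D.

Lift the region to Q̃, with its corners on lines e₁, …, e_d. Put g_i = g_{e_i}, and let σ_i be the direction in which we traverse e_i. Choose s₀ within D of the position of some corner, and put β(t) = α̃(s₀ + t).

All bands have length greater than R(100D), so these data form a (100D, R(100D))-polygon. The band between e_i and e_{i+1} is parallel exactly when σ_i ≠ σ_{i+1}. By Lemma 7, Σσ_i = 0, and so d = 4. It remains to show that no corner has weight 3/5.

Suppose a corner lies between bands of opposite non-zero signs. If either band were parallel, it would have 2D < |δ| ≤ 12D and so be awkward. Hence both are antiparallel, and three consecutive σ_i agree. This contradicts Σσ_i = 0.

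Suppose a corner of a good side lies between a pure spike and a tie. Both bands are parallel, so Σσ_i = 0 forces the signs to alternate. By Step 5 we may take s₀ = 0 or s₀ = ℓ. The spike gives a parabolic g_i⁻¹g_{i+1}, which contradicts Lemma 7.

So the weight is at most 2, which is the index.

**Conclusion.** The fictitious corners have total weight at most m. Summing all weights gives

T + m ≥ (8/5)(15/16)E = 3E/2.

This contradicts (∗), and proves Theorem 8. ∎

## 5. Bounding the periodic arcs

Let μ_j, λ_j be the standard meridian and longitude of the component L_j. Let 𝔽 be an algebraically closed field of characteristic other than 2. Call a representation ρ: G → SL₂(𝔽) *admissible* if the involved meridians have trace ±2 and the following hold.

**(a)** The image is non-abelian, and no ρ(μ_j) is ±I.

**(b)** The cocycles f: G → 𝔰𝔩₂(𝔽) with tr(f(μ_j)ρ(μ_j)) = 0 for all j form a space of dimension at most 3. Given (a), this says that they are all coboundaries.

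**(c)** For each uninvolved L_j, no eigenvalue of ρ(λ_j) has the form ∏_{i≠j} M_i^{lk(L_i,L_j)}, where M_i is an eigenvalue of ρ(μ_i).

**(d)** If L has exactly two components and both are involved, then τ₁τ₂ ≠ 1. Here τ_j is defined by ρ(μ_j) = ±(I + N_j) and ρ(λ_j) = ±(I + τ_jN_j), with N_j nilpotent.

**Lemma 9.** *If the crossing change is reducing, no admissible representation kills [x,y].*

*Proof.* Such a representation ρ factors through π₁W, which is a quotient of π₁X∘. If L∘ is the unknot, this contradicts (a). So let π₁X∘ = G₁ ∗ G₂ be the decomposition given by a splitting sphere.

Put V = 𝔰𝔩₂(𝔽). For v ∈ V, let f_v be the cocycle on G₁ ∗ G₂ that is zero on G₁ and is the coboundary of v on G₂. It restricts to a coboundary on every meridian.

The matrices ρ(x′) and ρ(y′) commute, and up to sign they are non-trivial unipotents. Hence

f_v([x′,y′]) = (1 − y′)f_v(x′) + (x′ − 1)f_v(y′)

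lies in the line (x′ − 1)(y′ − 1)V. So for v in a subspace of dimension at least 2, f_v descends to π₁W. Its pullback to G is a coboundary by (b), so f_v is a coboundary. This means that v ∈ V^{G₁} + V^{G₂}.

By (a), each V^{G_i} has dimension at most 1. So both are non-zero, and both ρ(G_i) are abelian.

If L_j is uninvolved, its longitude and linking numbers are unchanged by the crossing change. In the abelian group ρ(G_i) containing it, its longitude is the product of meridians prescribed by linking numbers. Taking eigenvalues contradicts (c).

Otherwise L has two components, both involved, with linking number k = ±1. The longitudes of L∘ are commutator products in the G_i, so ρ kills them. The longitudes of L and L∘ may be chosen to agree outside B. In π₁W they therefore differ by elements of the abelian group ⟨x,y⟩. Computing in H₁(W) = ℤ² identifies these elements, and gives ρ(λ₁) = ρ(y)^k and ρ(λ₂) = ρ(x)^k, with μ₁ = x and μ₂ = y. Thus τ₁N₁ = kN₂ and τ₂N₂ = kN₁. This contradicts (d). ∎

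**Proposition 10.** *One can compute a finite set of homotopy classes of arcs that contains the arc of every reducing crossing change.*

*Proof.* There are finitely many classes with ℓ below any given bound, and they can be listed. For longer arcs, Lemmas 3 and 5 and Theorem 8 provide an element g. Translate α̃(0) into a fixed compact set. There are then finitely many possibilities for p and g.

*Reduction to finitely many families.* If g is loxodromic, put A = ⟨g⟩. The points that g moves at most Λ₀ form a set that is compact modulo A.

If g is parabolic, let H be its horoball and A the stabiliser of H. The segment α̃[0,ℓ] lies in a fixed horoball concentric with H. Once ℓ exceeds a computable bound, its midpoint lies in the interior of H. By tameness, H then belongs to an uninvolved cusp, so α̃(ℓ) lies outside H. The points outside H that g moves at most Λ₀ form a set that is bounded modulo A.

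In both cases q = cq₀, where c ∈ A and q₀ lies in a computable finite set. Neither p nor q₀ is a fixed point of A. Fix such a family (p, q₀, A), and let y₀ be the meridian fixing q₀. Then y = cy₀c⁻¹. It remains to bound c.

*Choosing representations.* We use Thurston's deformation theory in the following form [NZ, MP]. A lift ρ₀ of the holonomy lies in a holomorphic family ρ_u, with one parameter u_j for each cusp. The elements μ_j and λ_j have corresponding eigenvalues ±exp(u_j/2) and ±exp(u_jτ_j(u)/2). The cusp shapes τ_j(0) have non-zero imaginary parts, all of the same sign. The traces of the meridians are local coordinates on the character variety, and their differentials are coordinates on H¹(G; 𝔰𝔩₂(ℂ)).

Thus ρ₀ satisfies (a), (b) and (d). Put u_j = 0 for the involved components. Conditions (a) and (b) persist near u = 0, and (c) holds off a proper analytic subset. If the meridian eigenvalues are algebraic, the character is an isolated solution of equations with algebraic coefficients. So ρ_u is then conjugate into SL₂ of a number field.

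We can therefore find admissible representations ρ over number fields with the following further properties.

- The group ρ(A) is diagonalisable, with eigenvalue character ψ. Its two eigenlines are not eigenlines of ρ(x) or ρ(y₀).
- For one such ρ, or for two together, the functions log|ψ| give a proper map from A to ℝ or ℝ².

For A = ⟨g⟩, any such ρ near ρ₀ works. If A is the j-th cusp group, take one representation with u_j nearly real and one with u_j nearly imaginary. These properties can be verified when they hold, so we find the representations by search.

*The unit equation.* Fix one such ρ, defined over a number field that contains the relevant eigenvalues. Let ξ and η be eigenvectors of ρ(x) and ρ(y₀). Then

Φ(c) := det(ξ, ρ(c)η) = a₊ψ(c) + a₋ψ(c)⁻¹, with a₊a₋ ≠ 0.

Compute a finite set S of primes, including those above 2, such that:

- ρ, ξ and η are S-integral;
- a₊, a₋ and the values of ψ are S-units;
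- modulo each prime outside S, the vectors ξ and η are non-zero and ρ is admissible.

This is possible because (a)–(d) are witnessed by the non-vanishing of finitely many algebraic numbers. For (b), use a minor of the linear system given by a presentation of G.

Suppose Φ(c) vanishes modulo a prime outside S. The reductions of ρ(x) and ρ(y) are unipotent up to sign and share an eigenvector, so they commute. By Lemma 9, this cannot happen for a reducing crossing change. So Φ(c) is an S-unit, and

Φ(c)ψ(c)/a₋ + (−a₊ψ(c)²/a₋) = 1

expresses 1 as a sum of two S-units.

The equation U + U′ = 1 has finitely many solutions in S-units, and they are effectively computable [EG, Chapter 4]. This bounds |log|ψ(c)|| for each chosen representation. So c lies in a computable finite set. ∎

## 6. Theorem 2 for hyperbolic links

By Lemma 4, a reducing crossing change is a full twist, in one of two directions, along a simple arc α in a connected essential surface F₁. This surface has bounded |χ| and at most one boundary curve on each torus, each meeting a meridian once.

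In a hyperbolic link exterior, the connected essential surfaces of bounded |χ| form finitely many isotopy classes, and they can be listed [Ma, §6.3]. So fix F₁, and fix a class (p,q) from Proposition 10.

Each lift of F₁ that has both p and q as cusps determines one homotopy class of arcs in F₁. Such a class contains at most one isotopy class of simple arcs, which we can find. The lifts with p as a cusp are the translates x^kF′, k ∈ ℤ, of one of them.

If F₁ is a fibre, the arcs for different k differ by the monodromy. They give isotopic crossing changes, so one value of k suffices.

Otherwise F₁ is not a virtual fibre, since it is embedded and non-separating. So its group is geometrically finite, by Thurston and Bonahon [Bo]. Put p at ∞. The rest of the limit set of F′ then lies in a Euclidean strip, and x translates transversely to that strip. Hence q is a cusp of x^kF′ for only finitely many k.

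These lifts can be found. They form the finite intersection of the axes of x and y in the Bass–Serre tree dual to F₁. Geodesics in this tree are computable, because membership in π₁F₁ is decidable [FW].

We obtain a finite list of candidate crossing changes. Perform each one and keep those that are reducing. ∎

## 7. General knots and links

### Essential tori

We use the following consequence of [Ta, Theorem 2.1 and Lemma 4.1].

*Let N be irreducible, with boundary a genus two surface Σ and possibly some tori. Let Γ ⊂ Σ be one essential separating curve, or three non-separating curves cutting Σ into two pairs of pants. Suppose Σ − Γ is incompressible. Let b be a component of Γ such that attaching a 2-handle along b gives a reducible manifold with no lens space summand. Let P ⊂ N be an orientable surface without sphere or disc components, which meets Γ minimally and meets b. Then either P is compressible, or there is a disc with interior disjoint from P bounded by an arc of b and an arc of P, or*

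−2χ(P) + |P ∩ Γ| ≥ 2|P ∩ b|.

**Lemma 11.** *Let L be a prime non-split link other than the Hopf link. The arc α of a crossing change that splits L can be isotoped off the JSJ tori of X.*

*Proof.* The manifold N is irreducible because X is. If two components are involved, put Γ = b. Otherwise, let Γ consist of b and a meridian of each of the two arcs of the involved component outside B.

Suppose Σ − Γ were compressible. Then b would bound a disc in N, since meridians do not. With one involved component this is impossible, as we would get a sphere disjoint from L∘ separating two arcs of one component. With two, L would be the Hopf link or have it as a summand. So Σ − Γ is incompressible.

Isotope the JSJ tori to minimise the number t of their intersections with α, and suppose t > 0. Let P be their intersection with N. Its boundary is t copies of a. So χ(P) = −t and |P ∩ Γ| = |P ∩ b| = 4t, and the inequality above fails. A compressing disc for P would let us reduce t. Hence there is a disc bounded by an arc of b and an arc of P.

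If the arc of b joins consecutive copies of a, the disc guides an isotopy that reduces t. Otherwise the arc runs from an outermost copy of a, round a meridian, and back. The disc then extends to an annulus between a JSJ torus and a meridian. Surgering the torus along it gives an essential meridional annulus, so L is composite. Both cases are contradictions. ∎

### Proof of Theorem 2

*Links with at least two components.* For the Hopf link, Lemma 4 shows that α is the spanning arc of its Seifert annulus. Otherwise, Lemma 11 puts α in one of the finitely many JSJ pieces Z.

By Fox's re-embedding theorem [Fo], Z is the exterior of a link L′ in S³, with the original meridians on Z ∩ ∂X. We find L′ by searching through Dehn fillings. The crossing change splits L′. For otherwise the modified piece would be irreducible with incompressible boundary, and X∘ would be irreducible.

If Z is hyperbolic, Section 6 lists the crossing changes that split L′, and we test each on L.

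If Z is Seifert fibred, then by [BM] there are two cases.

- L′ is a union of fibres of a Seifert fibration of S³. All its pairwise linking numbers are non-zero. So one crossing change can split it only if it has two components with linking number ±1. Then L′ is the Hopf link and Z = T² × I, which forces L to be the Hopf link.
- L′ is an unknot together with at least two of its meridians. By linking numbers, the central unknot is involved, so it is a component of L. It supports an essential meridional annulus in Z, so L is composite.

Both cases are excluded.

*Knots.* Hyperbolic knots are covered by Section 6. Composite knots have no unknotting crossing change [Sc]. The only torus knots with unknotting number one are the trefoils [KM]. For these, Lemma 4 and [CL, Theorem 6.1] give a single arc up to the monodromy.

Let K be a prime satellite knot. Fix a companion torus bounding a solid torus V ⊃ K. By Scharlemann and Thompson, any unknotting arc can be isotoped off this torus ([ST1], [ST2]; see [GL2, §1]). Re-embed V as the exterior of an unknot J. This gives a non-split link K′ ∪ J.

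This link is prime, since a non-trivial summand would be a local knot of K in V and would make K composite. An unknotting crossing change makes ∂V compressible inside V, so it splits K′ ∪ J. The link case now gives a finite list, which we test on K. ∎

### Proof of Theorem 1

For the unknot there is nothing to do. For other knots and for prime non-split links, list the reducing crossing changes by Theorem 2. For each, check whether the result is an unlink, split or totally split, and whether the two strands lie on distinct components.

*Composite non-split links with at least two components.* We claim that every splitting crossing change takes place in a prime factor and splits that factor.

The double branched covers of L and L∘ are both reducible. They are Dehn fillings, at distance two, of the double branched cover M of the tangle outside B. Reducible fillings of an irreducible manifold have distance at most one [GL1], so M is reducible.

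The equivariant sphere theorem now gives a sphere outside B that meets L in zero or two points and has essential lift. Since L is non-split, it meets L in two points. So L = L′ # L″, with L″ non-trivial and with the crossing change taking place in L′. A connected sum of non-split links is non-split, so the change splits L′. Induction proves the claim.

Conversely, a splitting crossing change in a prime factor can be performed in L, and it splits L. The result is totally split exactly when that factor becomes totally split and all other factors are knots. It is never an unlink. So all five questions reduce to the prime factors.

*Split links.* Here s(L) = s_d(L) = 0. Decompose L into non-split pieces. A crossing change alters a piece, regarded as a sublink, only if both strands lie in that piece. Hence u(L) = 1 exactly when one piece has u = 1 and all the others are unknots. Likewise, ts(L) = 1 or ts_d(L) = 1 exactly when one piece has that property and all the others are knots. These conditions have been shown to be decidable. ∎
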